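# Posterior Contraction for Log-Concave Priors Based on Image Space Approximation Rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rate of posterior contraction for arbitrary log-concave priors. For linear inverse problems in Gaussian white noise, the mean square posterior error in the image space agrees, up to the factors $1/4$ and $12$, with the error of the posterior computed from exact data. Hence the prior mass condition alone is sufficient for contraction, and for polynomial rates it is also necessary. We then show that posterior draws are as regular as the true solution. This bounds the error in any loss by a modulus of continuity, and it shows that the usual entropy conditions hold automatically in Hilbert norms. Finally we prove that prior mass alone suffices in exponential family models, including density estimation and logistic regression. For Besov priors we obtain minimax rates without rescaling for every $p\in[1,\infty)$.

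## 1. Introduction

We study the Bayesian approach to equations $Ax=g$, where $A$ is a bounded linear operator from a separable Banach space $\mathbb X$ to a separable Hilbert space $\mathbb Y$. The data are $g^\sigma=Ax^\dagger+\sigma W$, with Gaussian white noise $W$ and noise level $\sigma>0$. A prior $\Pi$ on $\mathbb X$ gives the posterior

$$\Pi(dx\mid g^\sigma)\propto\exp\Big(\frac{\langle g^\sigma,Ax\rangle}{\sigma^2}-\frac{\|Ax\|^2}{2\sigma^2}\Big)\,\Pi(dx).$$

The basic question is how fast this measure contracts to $x^\dagger$. The general theory of Ghosal, Ghosh and van der Vaart [11] obtains a rate $\varepsilon$ from two hypotheses. The first is the *prior mass condition*, which in our setting reads

$$\Pi\big(x:\|Ax-Ax^\dagger\|\le\varepsilon\big)\ge e^{-\varepsilon^2/\sigma^2}.\tag{1.1}$$

The second is the existence of a *sieve*, a set of small metric entropy whose complement has exponentially small prior mass. Prior mass alone does not even guarantee consistency in general [3]. One can dispense with the sieve by raising the likelihood to a power less than one [4, 24, 25], but this changes the posterior.

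For Gaussian priors, van der Vaart and van Zanten [23] construct the sieve from prior mass by Gaussian isoperimetry, and Castillo [6] gives lower bounds. Many priors in use are log-concave but not Gaussian. Examples are Besov priors [16], Gaussian priors weighted by a total variation term, and Gaussian priors conditioned on a convex constraint.

The closest work beyond the Gaussian case is due to Agapiou, Dashti and Helin [1]. They treat product priors with coordinate densities proportional to $e^{-|t|^p/p}$, $1\le p\le2$, by a concentration inequality of Talagrand. Their entropy bound contains an additional term, which in density estimation leads to rates slower than the minimax rate for $p<2$. Optimal rates have since been obtained for particular Laplace priors [2, 8, 13]. All these arguments use the specific form of the prior. To our knowledge it has been open whether log-concavity by itself makes prior mass sufficient. We prove that it does in the white noise model and in exponential families, and we give a converse in white noise.

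The plan of the proof comes from Miller's work [19] on Tikhonov regularization with a convex penalty and deterministic noise. He pushes the penalty forward to $\mathbb Y$ and measures the regularity of a solution by the image space error for exact data. This error is given by the derivative of the minimal value function, which is convex in the regularization parameter $\alpha$ and concave in $1/\alpha$. He then shows that minimizers inherit the regularity of the solution and, following [10], concludes with the modulus of continuity.

We replace the minimum by an integral. Both convexity properties survive, and they let us compare the true posterior with measures that are easy to control. The inheritance of regularity needs a different argument, based on a random projection.

Section 2 contains the statements. Sections 3, 4 and 5 contain the proofs, and Section 6 lists what remains open.

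## 2. Main results

### 2.1. Contraction in the image space

**Assumption 2.1.** $\Pi$ is a log-concave Borel probability measure on $\mathbb X$. That is,
$$\Pi(sB+(1-s)B')\ge\Pi(B)^s\,\Pi(B')^{1-s}$$
for all compact $B,B'\subset\mathbb X$ and all $s\in(0,1)$.

This assumption is in force throughout. No symmetry or product structure is required.

For $x\in\mathbb X$ and $\sigma>0$ we define

$$G_x(\sigma)=-\log\int e^{-\|Az-Ax\|^2/2\sigma^2}\,\Pi(dz),$$

$$m_x(\sigma)=e^{G_x(\sigma)}\int\|Az-Ax\|^2\,e^{-\|Az-Ax\|^2/2\sigma^2}\,\Pi(dz).$$

Thus $m_x(\sigma)$ is the mean square error in $\mathbb Y$ of the posterior computed from the exact data $Ax$. The functions $G_x$ and $m_x$ play the roles of the minimal value function and the squared image space approximation error in [19], with $\alpha=\sigma^2$.

We write $\hat x$ for a draw from $\Pi(\cdot\mid g^\sigma)$. The symbols $\mathbb P$ and $\mathbb E$ refer to the joint law of the noise and the draw.

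**Theorem 1.** *Let $x^\dagger\in\mathbb X$, $\sigma>0$ and $m=m_{x^\dagger}(\sigma)$. Then*

$$\tfrac14\,m\le\mathbb E\|A\hat x-Ax^\dagger\|^2\le12\,m.\tag{2.1}$$

*Moreover, for all $t>0$,*

$$\mathbb P\big(\|A\hat x-Ax^\dagger\|^2>36m+52\sigma^2t\big)\le3e^{-t},\tag{2.2}$$

$$\mathbb P\big(\|A\hat x-Ax^\dagger\|^2\le m/16\big)\le2e^{-m/(128\sigma^2)}.\tag{2.3}$$

*In particular, (1.1) implies $\mathbb E\|A\hat x-Ax^\dagger\|^2\le36\,\varepsilon^2$.*

The proof is given in Section 3.2. The constants are universal, so the prior may depend on $\sigma$. Whenever $m/\sigma^2\to\infty$, the posterior contracts at the rate $\sqrt m$ and at no faster rate. For least squares under a convex constraint, a characterization of the error by a deterministic quantity is due to Chatterjee [7].

For $\beta\in(0,1)$ and $\varrho>0$ we introduce the source sets

$$K_\beta^\varrho=\{x\in\mathbb X:\ m_x(s)\le\varrho^2s^{2\beta}\text{ for all }s>0\}.$$

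**Theorem 2.** *Fix the prior, $x^\dagger\in\mathbb X$ and $\beta\in(0,1)$. The following are equivalent.*

*(i) For every function with $M(\sigma)\to\infty$ as $\sigma\to0$, we have $\mathbb P(\|A\hat x-Ax^\dagger\|>M(\sigma)\sigma^\beta)\to0$.*

*(ii) $x^\dagger\in K_\beta^\varrho$ for some $\varrho>0$.*

*(iii) There is $c>0$ such that $\Pi(\|Ax-Ax^\dagger\|\le\varepsilon)\ge\exp(-c\,\varepsilon^{2-2/\beta})$ for all $\varepsilon\in(0,1]$.*

Up to constants, (iii) is (1.1) with $\varepsilon=\sigma^\beta$. The proof is in Section 3.3.

### 2.2. Contraction for general loss functions

The next result says that if one point has enough prior mass nearby, then so do most points. Put $c_0=e^{10}$.

**Theorem 3.** *Let $k\ge1$ be an integer with $G_{x^\dagger}(\sigma)\le k$, and let*

$$F=\big\{x\in\mathbb X:\ \Pi\big(z:\|Az-Ax\|\le c_0\sigma\sqrt k\big)\ge e^{-10k}\big\}.$$

*Then $\Pi(\mathbb X\setminus F)\le e^{-k}$. The set $A(F)$ can be covered by at most $e^{10k}$ closed balls of radius $2c_0\sigma\sqrt k$. Every $x\in F$ satisfies $G_x(\sigma)\le(10+c_0^2/2)\,k$.*

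Thus (1.1) produces a sieve for every log-concave prior.

Now let $L:\mathbb X\times\mathbb X\to[0,\infty]$ be any loss function. Its modulus of continuity on $K\subset\mathbb X$ is

$$\Omega(\delta,K)=\sup\{L(x,x'):\ x,x'\in K,\ \|Ax-Ax'\|\le\delta\}.$$

**Theorem 4.** *For each $\beta\in(0,1)$ there is $C\ge1$, depending only on $\beta$, with the following property. Let $x^\dagger\in K_\beta^\varrho$ and $D:=\varrho^2\sigma^{2\beta-2}\ge1$. Then, with probability at least $1-5e^{-D}$,*

$$\hat x\in K_\beta^{C\varrho},\qquad\|A\hat x-Ax^\dagger\|\le C\varrho\sigma^\beta,\qquad L(\hat x,x^\dagger)\le\Omega\big(C\varrho\sigma^\beta,K_\beta^{C\varrho}\big).$$

Both theorems are proved in Section 4. A modulus of continuity is used for posteriors in [15], on sets that have to be constructed for each prior. Here the source set of the true solution serves this purpose.

#### Example 1: Besov priors

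Let $(\psi_{jk})$ be an orthonormal basis of periodized, compactly supported, continuous wavelets on the torus $\mathbb T^d$. It has $\asymp2^{jd}$ elements at level $j\ge0$. Write $f_x=\sum x_{jk}\psi_{jk}$ and $x_j=(x_{jk})_k$. We use the standard estimate

$$\Big\|\sum_kx_{jk}\psi_{jk}\Big\|_{L^q}\lesssim2^{j(d/2-d/q)}\|x_j\|_q,\qquad1\le q\le\infty.\tag{2.4}$$

The sequence norm of the Besov space $B^\alpha_{q,\infty}$ is $\|x\|_{\alpha,q}=\sup_j2^{j(\alpha+d/2-d/q)}\|x_j\|_q$. From now on $\alpha>0$ denotes a smoothness index. For $p\in[1,\infty)$ consider the prior

$$x_{jk}=\tau_j\zeta_{jk},\qquad\tau_j=2^{-j(\alpha+d/2)},\tag{2.5}$$

where the $\zeta_{jk}$ are independent with density proportional to $e^{-|t|^p}$.

Let $\mathbb X=\ell^2$ and suppose that $\|Ax\|^2\asymp\sum_j2^{-2ja}\|x_j\|_2^2$ for some $a>0$. The operator need not be diagonal, so the posterior need not factorize.

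**Corollary 2.2.** *Let $q=\min(p,2)$ and $\|x^\dagger\|_{\alpha,\max(p,2)}\le R$. There is $C$, independent of $x^\dagger$ and $\sigma\in(0,1]$, such that*

$$\mathbb P\Big(\|f_{\hat x}-f_{x^\dagger}\|_{L^q}>C\sigma^{\frac{\alpha}{\alpha+a+d/2}}\Big)\le5\exp\big(-\sigma^{-\frac{d}{\alpha+a+d/2}}\big).$$

The exponent is the usual minimax exponent for $a$-times smoothing operators [9]. For the Gaussian case $p=2$ see [14]. The proof is in Section 4.3.

### 2.3. Independent observations

Now let $Y_1,\dots,Y_n$ be independent with densities $q_1,\dots,q_n$. The model assigns to $x\in\mathbb X$ positive densities $p_{x,i}$, jointly measurable in the parameter and the observation. We assume

$$p_{(x+x')/2,\,i}=\frac{\sqrt{p_{x,i}\,p_{x',i}}}{\int\sqrt{p_{x,i}\,p_{x',i}}}\qquad\text{for all }x,x',i.\tag{2.6}$$

This holds for exponential families whose natural parameter is affine in $x$. It covers logistic and Poisson regression with the canonical link, and density estimation with a prior on the log-density.

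With the Hellinger distance $H^2(p,p')=\int(\sqrt p-\sqrt{p'})^2$, put

$$d_n(x)^2=\sum_{i=1}^nH^2(q_i,p_{x,i}),\qquad\mathcal K_n(x)=\sum_{i=1}^n\int q_i\log\frac{q_i}{p_{x,i}}.$$

**Theorem 5.** *Under (2.6) the posterior satisfies*

$$\mathbb E\log\int e^{d_n(x)^2/2}\,\Pi(dx\mid Y_1,\dots,Y_n)\le-\log\int e^{-2\mathcal K_n(x)}\,\Pi(dx).$$

*In particular, $\Pi(\mathcal K_n\le n\varepsilon^2)\ge e^{-n\varepsilon^2}$ implies $\mathbb E\,d_n(\hat x)^2/n\le6\varepsilon^2$.*

Bounds of this kind are known for tempered posteriors [4, 25]. Theorem 5 concerns the posterior itself.

For models without the structure (2.6), Theorem 3 supplies the sieve as soon as the Hellinger distance is dominated by a Hilbert seminorm.

**Corollary 2.3.** *Let the observations be i.i.d. with density $p^\dagger=p_{x^\dagger}$, in any jointly measurable model with $H(p_x,p_{x'})\le\|Ax-Ax'\|$. Let $\varepsilon_n\to0$ and $n\varepsilon_n^2\to\infty$. Suppose that*

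$$\Pi\Big(x:\ \|Ax-Ax^\dagger\|\le\varepsilon_n,\ \int p^\dagger\log\frac{p^\dagger}{p_x}\le\varepsilon_n^2,\ \int p^\dagger\log^2\frac{p^\dagger}{p_x}\le\varepsilon_n^2\Big)\ge e^{-n\varepsilon_n^2}.$$

*Then $\mathbb P(H(p_{\hat x},p^\dagger)>M\varepsilon_n)\to0$ for some constant $M$.*

#### Example 2: Density estimation

Take the prior (2.5) on the space $\mathbb X=\{x:\sum_j2^{jd/2}\|x_j\|_\infty<\infty\}$, and let $p_x=e^{f_x}/\int e^{f_x}$.

**Corollary 2.4.** *Let $p\in[1,\infty)$ and $\alpha>0$. If the observations are i.i.d. with density $p_{x^\dagger}$ and $\|x^\dagger\|_{\alpha,\infty}\le R$, then*
$$\mathbb E\,H^2(p_{\hat x},p_{x^\dagger})\le Cn^{-2\alpha/(2\alpha+d)},$$
*with $C$ independent of $x^\dagger$ and $n$.*

This is the minimax rate for Hölder densities. So the loss in [1] for $p<2$ is not a property of these priors. The results of this subsection are proved in Section 5.

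## 3. Image space bounds

Fix $x^\dagger$ and $\sigma$. Let $\mu$ be the law of $h=\sigma^{-1}A(x-x^\dagger)$ under $\Pi$. The posterior law of $h$ is proportional to $e^{W(h)-\|h\|^2/2}\mu(dh)$. By Appendix B, $W$ is almost surely a Borel linear functional on a subspace of full $\mu$-measure.

### 3.1. Convexity properties

**Lemma 3.1.** *Let $w$ be a Borel linear functional on a Borel subspace of full $\mu$-measure, and put*

$$\Phi(b)=\log\int e^{w(h)-b\|h\|^2/2}\,\mu(dh),\qquad b>0.$$

*Suppose $\Phi(1)<\infty$. Then $\Phi$ is finite, smooth and convex, and $\theta\mapsto\Phi(1/\theta)$ is concave. If $M$ is the mean of $\|h\|^2$ under the probability measure proportional to $e^{w(h)-\|h\|^2/2}\mu(dh)$, then*

$$\Phi(1)-\Phi(3)\le M,\qquad M\le4\big(\Phi(1)-\Phi(2)\big),\tag{3.1}$$

$$M\le12\big(\Phi(2)-\Phi(3)\big),\qquad\Phi(\tfrac12)-\Phi(1)\le M/2.\tag{3.2}$$

*Proof.* The function $(h,\theta)\mapsto\|h\|^2/\theta$ is jointly convex. Hence the Prékopa–Leindler inequality (Lemma A.1) shows that $\phi(\theta):=\Phi(1/\theta)$, with values in $(-\infty,\infty]$, satisfies
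$$\phi(s\theta+(1-s)\theta')\ge s\phi(\theta)+(1-s)\phi(\theta').$$
Since $\phi(1)$ is finite, so is $\phi(\theta)$ for every $\theta>0$. As the logarithm of a Laplace transform, $\Phi$ is then smooth and convex, and $\phi'(1)=-\Phi'(1)=M/2$.

The first inequality in (3.1) is the tangent bound for $\Phi$ at $1$. By concavity, $\phi'(1)$ is at most the slope of $\phi$ on $[\frac12,1]$ and on $[\frac13,\frac12]$, and at least its slope on $[1,2]$. These are the other three inequalities. ∎

**Lemma 3.2.** *For every $x\in\mathbb X$, the function $m_x$ is non-decreasing and bounded, and*

$$G_x(\sigma)=\int_\sigma^\infty\frac{m_x(s)}{s^3}\,ds,\qquad m_x(\sigma)\le2\sigma^2G_x(\sigma).\tag{3.3}$$

*For $\varepsilon>0$, the prior mass $\pi_\varepsilon=\Pi(z:\|Az-Ax\|\le\varepsilon)$ satisfies*

$$\pi_\varepsilon\,e^{-\varepsilon^2/2\sigma^2}\le e^{-G_x(\sigma)}\le\pi_\varepsilon+e^{-\varepsilon^2/2\sigma^2}.\tag{3.4}$$

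*Proof.* As a function of $\sigma^{-2}$, $G_x$ is concave with derivative $m_x/2$. It tends to $0$ as $\sigma\to\infty$. This gives the monotonicity of $m_x$ and the identity in (3.3), and these two facts give the inequality in (3.3).

Monotonicity also gives $m_x\le\int\|Az-Ax\|^2\,\Pi(dz)$, which is finite by Appendix A. For (3.4), split the integral defining $G_x$ at radius $\varepsilon$. ∎

### 3.2. Proof of Theorem 1

Dividing $A$ by $\sigma$, we may assume $\sigma=1$. Write $\Phi_W$ and $\Phi_0$ for the function in Lemma 3.1 with $w=W$ and $w=0$, and put $\Phi_0(0)=0$.

Let $\nu\propto e^{-\|h\|^2/2}\mu$ be the posterior for exact data, and let $\nu_W\propto e^{W}\nu$ be the true posterior. The mean of $\|h\|^2$ under $\nu$ is $m$. Denote its mean under $\nu_W$ by $\hat m$.

Since $\mathbb E e^{W(h)}=e^{\|h\|^2/2}$, we have

$$\mathbb E\,e^{\Phi_W(b)}=e^{\Phi_0(b-1)},\qquad b\ge1.\tag{3.5}$$

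In particular Lemma 3.1 applies to $\Phi_W$ almost surely.

The variable $\eta=\int W\,d\nu$ is a centered Gaussian with variance $\|\int h\,d\nu\|^2\le m$. Jensen's inequality for $\nu$ gives

$$\Phi_W(b)\ge\Phi_0(1)+\eta-(b-1)\,m/2,\qquad b\ge1.\tag{3.6}$$

By (3.5) and (3.6), $\Phi_W(b)$ is integrable for $b\ge1$. Since $m/2+t\ge\sqrt{2mt}$, we also have

$$\mathbb P(\eta<-m/2-t)\le e^{-t}.\tag{3.7}$$

*Proof of (2.1).* From (3.5) we get $\mathbb E\Phi_W(2)\le\Phi_0(1)$. From (3.6) we get $\mathbb E\Phi_W(3)\ge\Phi_0(1)-m$. So (3.2) yields $\mathbb E\hat m\le12m$.

In the other direction, (3.1), (3.5) and (3.6) give

$$\mathbb E\hat m\ge\mathbb E\Phi_W(1)-\mathbb E\Phi_W(3)\ge\Phi_0(1)-\Phi_0(2)\ge m/4.$$

*Proof of (2.2).* We use Markov's inequality in (3.5), together with (3.6) and (3.7). With probability at least $1-2e^{-t}$,

$$\Phi_W(2)\le\Phi_0(1)+t,\qquad\Phi_W(3)\ge\Phi_0(1)-\tfrac32m-t.$$

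On this event (3.2) gives

$$\log\int e^{\|h\|^2/4}\,d\nu_W=\Phi_W(\tfrac12)-\Phi_W(1)\le\hat m/2\le9m+12t.$$

Hence $\nu_W(\|h\|^2>36m+52t)\le e^{-t}$ on this event, and (2.2) follows.

*Proof of (2.3).* We bound the numerator and the denominator of the posterior separately, as in [6], but with $\nu$ in place of the prior. Let $B=\{\|h\|^2\le m/16\}$. By (3.1),

$$\mathbb E\int_Be^W\,d\nu=\int_Be^{\|h\|^2/2}\,d\nu\le e^{m/16}\,e^{\Phi_0(2)-\Phi_0(1)}\le e^{-3m/16}.$$

Outside an event of probability at most $e^{-m/128}$, we have $\int e^W d\nu\ge e^\eta\ge e^{-m/8}$. Therefore $\mathbb E\,\nu_W(B)\le e^{-m/16}+e^{-m/128}$, which gives (2.3).

Finally, (1.1) and Lemma 3.2 give $m_{x^\dagger}(\sigma)\le3\varepsilon^2$. This proves the last assertion. ∎

### 3.3. Proof of Theorem 2

By (3.3), for every $x\in\mathbb X$,

$$x\in K_\beta^\varrho\quad\Longrightarrow\quad G_x(s)\le\frac{\varrho^2s^{2\beta-2}}{2-2\beta}\ \text{ for all }s>0,\tag{3.8}$$

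$$G_x(s)\le\tfrac12\varrho^2s^{2\beta-2}\ \text{ for all }s>0\quad\Longrightarrow\quad x\in K_\beta^\varrho.\tag{3.9}$$

*(ii) ⇒ (i).* This follows from (2.1) and Markov's inequality.

*(i) ⇒ (ii).* Suppose (ii) fails. Since $m_{x^\dagger}$ is bounded, there are $\sigma_l\downarrow0$ with $m_{x^\dagger}(\sigma_l)/\sigma_l^{2\beta}\to\infty$. Then also $m_{x^\dagger}(\sigma_l)/\sigma_l^2\to\infty$. So (2.3) contradicts (i) for any $M$ with $M(\sigma_l)=m_{x^\dagger}(\sigma_l)^{1/2}/(4\sigma_l^\beta)$.

*(ii) ⇒ (iii).* By (3.8) there is $c_1\ge1$ with $G_{x^\dagger}(s)\le c_1s^{2\beta-2}$ for all $s$. Given $\varepsilon\le1$, define $s\le1$ by $\varepsilon^2=4c_1s^{2\beta}$, and put $T=c_1s^{2\beta-2}\ge1$. Then (3.4) gives
$$\pi_\varepsilon\ge e^{-T}-e^{-2T}\ge e^{-2T}.$$
The number $T$ is a constant multiple of $\varepsilon^{2-2/\beta}$.

*(iii) ⇒ (ii).* For $s\le1$, use (3.4) with $\varepsilon=s^\beta$ and then (3.3). This gives $m_{x^\dagger}(s)\le(2c+1)s^{2\beta}$. For $s>1$, use that $m_{x^\dagger}$ is bounded. ∎

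## 4. Regularity of posterior draws

### 4.1. Proof of Theorem 3

In dimension $k$ the assertion follows from a volume argument. We reduce to this case by a Gaussian projection. Random projections are used in a related way for small ball estimates in [20] and for covering estimates in [18].

Let $\mu$ be as in Section 3, so that $\int e^{-\|z\|^2/2}\mu(dz)\ge e^{-k}$. Take independent white noises $W_1,\dots,W_k$ and put
$$\Gamma z=k^{-1/2}(W_1(z),\dots,W_k(z))\in\mathbb R^k.$$
For $y\in\mathbb R^k$ define

$$u(y)=\int e^{-|y-\Gamma z|^2/2}\,\mu(dz),\qquad v(y)=\int e^{-|y-\Gamma z|^2}\,\mu(dz).$$

*Step 1: a bound for fixed $\Gamma$.* Lemma A.1 gives $v(y/2)\ge\sqrt{v(y)v(0)}$. Since $\int v\,dy=\pi^{k/2}$, it follows that

$$\int v(y)^{1/2}\,dy\le2^k\pi^{k/2}\,v(0)^{-1/2}.\tag{4.1}$$

From $|y-\Gamma z|^2\ge\frac12|y'-\Gamma z|^2-|y-y'|^2$ we get $v(y)\le e^{|y-y'|^2}u(y')$. Equivalently,

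$$e^{-\frac32|y-y'|^2}\,u(y')^{-1/2}\le e^{-|y-y'|^2}\,v(y)^{-1/2}.$$

Put $y'=\Gamma h$ and integrate with respect to $dy\,\mu(dh)$. The left side gives $(2\pi/3)^{k/2}\int u(\Gamma h)^{-1/2}\mu(dh)$, and the right side gives $\int v^{1/2}dy$. With (4.1) we obtain

$$\int u(\Gamma h)^{-1/2}\,\mu(dh)\le6^{k/2}\,v(0)^{-1/2}.\tag{4.2}$$

*Step 2: a good event.* Let $\rho\propto e^{-\|z\|^2}\mu$. By Jensen's inequality, $\int e^{-\|z\|^2}d\mu\ge e^{-2k}$. Applying Jensen's inequality to $\rho$ then gives

$$0\le-\log v(0)\le2k+\int\big(|\Gamma z|^2-\|z\|^2\big)\,\rho(dz).$$

The last integral has mean zero. By Markov's inequality, the event $\mathcal G=\{v(0)\ge e^{-4k}\}$ has probability at least $1/2$.

*Step 3: averaging over $\Gamma$.* The vector $\Gamma(h-z)$ has law $N(0,\|h-z\|^2I_k/k)$. Therefore

$$S(h):=\mathbb E\,u(\Gamma h)=\int\Big(1+\frac{\|h-z\|^2}{k}\Big)^{-k/2}\mu(dz).$$

We have $S(h)\ge\frac12\mathbb E[u(\Gamma h)\mid\mathcal G]$. So Jensen's inequality and (4.2) give

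$$\int S^{-1/2}\,d\mu\le\sqrt2\;\mathbb E\Big[\int u(\Gamma h)^{-1/2}\mu(dh)\,\Big|\,\mathcal G\Big]\le\sqrt2\,6^{k/2}e^{2k}\le e^{7k/2}.$$

Hence $\mu(S<e^{-9k})\le e^{-k}$.

If $S(h)\ge e^{-9k}$, we split the integral defining $S$ at radius $c_0\sqrt k$ and find

$$\mu\big(z:\|z-h\|\le c_0\sqrt k\big)\ge e^{-9k}-c_0^{-k}=e^{-9k}-e^{-10k}\ge e^{-10k}.$$

This proves $\Pi(\mathbb X\setminus F)\le e^{-k}$.

*Step 4: covering.* Consider points of $A(F)$ at mutual distances greater than $2c_0\sigma\sqrt k$. They are the centers of disjoint balls, each of mass at least $e^{-10k}$ under the image of $\Pi$. So there are at most $e^{10k}$ of them, and a maximal such family gives the covering. The bound on $G_x$ follows from (3.4). ∎

### 4.2. Proof of Theorem 4

Constants in this proof depend only on $\beta$. Put $\psi(s)=\varrho^2s^{2\beta-2}$ and $G=G_{x^\dagger}(\sigma)$. By (3.8) we have $G_{x^\dagger}\lesssim\psi$.

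*Image space bound.* By (2.2) with $t=D$, outside an event of probability at most $3e^{-D}$,

$$\|A\hat x-Ax^\dagger\|^2\le88\,\varrho^2\sigma^{2\beta}.\tag{4.3}$$

*Regularity at scales $s\le\sigma$.* In the normalization of Section 3.2 we have $\Phi_0(1)=-G$, and $m\le2G$ by (3.3). So (3.6) and (3.7) show that $e^{\Phi_W(1)}\ge e^{-2G-D}$ with probability at least $1-e^{-D}$. The unnormalized posterior mass of a Borel set $B\subset\mathbb X$ has mean $\Pi(B)$. Hence

$$\mathbb P(\hat x\in B)\le e^{-D}+e^{2G+D}\,\Pi(B).\tag{4.4}$$

For $j\ge0$ let
$$s_j=2^{-j}\sigma,\qquad k_j=\lceil G_{x^\dagger}(s_j)+2G+2D+j+1\rceil.$$
Let $F_j$ be the set of Theorem 3 for the pair $(s_j,k_j)$, and let $B=\bigcup_j(\mathbb X\setminus F_j)$. Then $\Pi(B)\le e^{-2G-2D}$, so (4.4) gives $\mathbb P(\hat x\in B)\le2e^{-D}$.

Since $\psi(s_j)=D\,4^{j(1-\beta)}$ and $D\ge1$, we have $k_j\lesssim\psi(s_j)$. For $\hat x\notin B$, Theorem 3 therefore gives $G_{\hat x}(s_j)\lesssim\psi(s_j)$ for all $j$. By monotonicity of $G_{\hat x}$, we get $G_{\hat x}(s)\lesssim\psi(s)$ for all $s\le\sigma$.

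*Regularity at scales $s>\sigma$.* We use
$$\tfrac12\|Az-A\hat x\|^2\le\|Az-Ax^\dagger\|^2+\|A\hat x-Ax^\dagger\|^2.$$
Together with Jensen's inequality and (4.3), this gives

$$G_{\hat x}(s)\le2G_{x^\dagger}(s)+s^{-2}\|A\hat x-Ax^\dagger\|^2\lesssim\psi(s).$$

Now (3.9) yields $\hat x\in K_\beta^{C\varrho}$. Since $x^\dagger$ lies in the same set, (4.3) gives the bound on the loss. ∎

### 4.3. Proof of Corollary 2.2

Put
$$\beta=\frac{\alpha+a}{\alpha+a+d/2},\qquad r_j=2^{-j(\alpha+a+d/2)},$$
so that $r_j^{2\beta-2}=2^{jd}$. We show that $K_\beta^\varrho$ lies between two Besov balls.

Replacing $\|A\cdot\|$ by an equivalent norm bounds $G_x(s)$ from both sides by values at constant multiples of $s$. In view of (3.8) and (3.9), we may thus use the diagonal norm for these inclusions. By independence,

$$G_x(s)=\sum_{j,k}\gamma\Big(\frac{x_{jk}}{\tau_j},\frac s{r_j}\Big),\qquad\gamma(t,b):=-\log\mathbb E\,e^{-(\zeta-t)^2/2b^2}\ge0,$$

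where $\zeta$ has the law of the $\zeta_{jk}$. With positive constants depending on $p$,

$$\gamma(t,b)\lesssim1+\log(1/b)+|t|^p\quad(b\le1),\qquad\gamma(t,b)\lesssim\frac{1+t^2}{b^2},\qquad\gamma(t,1)\ge c|t|^q-C.$$

The first bound follows by restricting the expectation to $|\zeta-t|\le b$. The second is Jensen's inequality. The third follows from $e^{-\gamma(t,1)}\le\mathbb P(|\zeta|\ge|t|/2)+e^{-t^2/8}$.

*The true solution lies in a source set.* By Hölder's inequality,
$$\sum_k\big(|x^\dagger_{jk}/\tau_j|^p+|x^\dagger_{jk}/\tau_j|^2\big)\lesssim2^{jd}.$$
For $s\le1$ let $J$ be the largest index with $r_J\ge s$. The first two bounds on $\gamma$ give

$$G_{x^\dagger}(s)\lesssim\sum_{j\le J}2^{jd}(1+J-j)+\sum_{j>J}2^{jd}\,2^{-(j-J)(2\alpha+2a+d)}\lesssim2^{Jd}\le s^{2\beta-2}.$$

For $s>1$ the second bound gives $G_{x^\dagger}(s)\lesssim s^{-2}\le s^{2\beta-2}$. By (3.9), $x^\dagger\in K_\beta^\varrho$ for some $\varrho\ge1$ that is uniform over the ball of radius $R$.

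*The source set is bounded.* Let $x\in K_\beta^{C\varrho}$. We apply (3.8) at $s=r_j$, keep only the terms of level $j$, and use the third bound on $\gamma$. This gives $\sum_k|x_{jk}/\tau_j|^q\lesssim2^{jd}$ for every $j$, that is, $\|x\|_{\alpha,q}\lesssim1$.

*The modulus.* Let $y$ be a difference of two elements of $K_\beta^{C\varrho}$ with $\|Ay\|\le\delta$. Since $q\le2$, we have
$$2^{j(d/2-d/q)}\|y_j\|_q\lesssim\|y_j\|_2\lesssim2^{ja}\delta.$$
By (2.4),

$$\|f_y\|_{L^q}\lesssim\sum_j\min(2^{ja}\delta,\,2^{-j\alpha})\lesssim\delta^{\alpha/(\alpha+a)}.$$

Theorem 4 completes the proof. ∎

## 5. Independent observations

### 5.1. Proof of Theorem 5

The first step is a variant of Maurey's derivation of concentration from the Prékopa–Leindler inequality [17]. Put

$$\Lambda(x)=\prod_i\frac{p_{x,i}(Y_i)}{q_i(Y_i)},\qquad Z=\int\Lambda\,d\Pi,\qquad d_n(x,x')^2=\sum_iH^2(p_{x,i},p_{x',i}).$$

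Then $\mathbb EZ\le1$. We have $\int\sqrt{pp'}=1-H^2(p,p')/2\le e^{-H^2(p,p')/2}$. So (2.6) gives

$$\Lambda\Big(\frac{x+x'}2\Big)\ge\sqrt{\Lambda(x)\Lambda(x')}\;e^{d_n(x,x')^2/2}.$$

The triangle inequality gives $d_n(x,x')^2\ge\frac12d_n(x)^2-d_n(x')^2$. Hence Lemma A.1 yields

$$Z^2\ge\int\Lambda\,e^{d_n^2/2}\,d\Pi\cdot\int\Lambda\,e^{-d_n^2}\,d\Pi.$$

In other words,

$$\log\int e^{d_n^2/2}\,d\Pi(\cdot\mid Y_1,\dots,Y_n)\le\log Z-\log\int\Lambda\,e^{-d_n^2}\,d\Pi.\tag{5.1}$$

Let $G=-\log\int e^{-2\mathcal K_n}d\Pi$, which we may assume to be finite. Put $\rho=e^{G-2\mathcal K_n}\Pi$. By Jensen's inequality,

$$\log\int\Lambda\,e^{-d_n^2}\,d\Pi\ge-G+\int\big(\log\Lambda-d_n^2+2\mathcal K_n\big)\,d\rho.$$

Fubini's theorem applies, because $\mathbb E|\log\Lambda|\le\mathcal K_n+2$ and $\int\mathcal K_n\,d\rho<\infty$. Since $\mathbb E\log\Lambda=-\mathcal K_n$ and $d_n^2\le\mathcal K_n$, the last integral has non-negative mean. Also $\mathbb E\log Z\le0$. Taking expectations in (5.1) proves the first assertion.

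The second assertion follows from Jensen's inequality and $G\le3n\varepsilon^2$. ∎

### 5.2. Proof of Corollary 2.3

We use [12, Thm. 2.1] in the following form. Let $\varepsilon_n\to0$ and $n\varepsilon_n^2\to\infty$, and assume:

- The densities satisfying the two Kullback–Leibler bounds of the corollary have prior mass at least $e^{-n\varepsilon_n^2}$.
- There are sets of densities whose complements have prior mass at most $e^{-5n\varepsilon_n^2}$, and whose Hellinger packing numbers at distance $C\varepsilon_n$ are at most $e^{Cn\varepsilon_n^2}$.

Then the posterior mass outside a Hellinger ball of radius $M\varepsilon_n$ around $p^\dagger$ tends to zero in probability, for $M$ large enough.

The first hypothesis holds by assumption. For the second, take $\sigma=n^{-1/2}$. Then (3.4) gives $G_{x^\dagger}(\sigma)\le\frac32n\varepsilon_n^2$. Apply Theorem 3 with $k=\lceil5n\varepsilon_n^2\rceil$. Since $\sigma\sqrt k\lesssim\varepsilon_n$, the set $\{p_x:x\in F\}$ has the required properties. ∎

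### 5.3. Proof of Corollary 2.4

The model satisfies (2.6). Let $J\ge0$, and consider the event that $|x_{jk}-x^\dagger_{jk}|\le\tau_J$ for all $j\le J$ and all $k$, and that

$$\sum_{j>J}\|x_j\|_2^2\le C2^{-2J\alpha},\qquad\sum_{j>J}2^{jd/2}\|x_j\|_\infty\le C.$$

Since $|x^\dagger_{jk}|\le R\tau_j$, each condition at a level $j\le J$ has probability at least $c\,\tau_J/\tau_j$. By independence, they hold together with probability at least $\exp(-C2^{Jd})$.

We have $\mathbb E\|x_j\|_2^2\lesssim2^{-2j\alpha}$ and $\mathbb E\|x_j\|_\infty\lesssim(1+j)\tau_j$. So for large $C$ the two remaining conditions hold with probability at least $1/2$, independently of the lower levels.

On this event the function $w=f_x-f_{x^\dagger}$ satisfies $\|w\|_{L^\infty}\lesssim1$ and $\|w\|_{L^2}^2\lesssim2^{-2J\alpha}$. As $p_{x^\dagger}$ is bounded,

$$\frac{\mathcal K_n(x)}n=\log\int e^wp_{x^\dagger}-\int w\,p_{x^\dagger}\le\int(e^w-1-w)\,p_{x^\dagger}\lesssim2^{-2J\alpha}.$$

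Theorem 5 gives $\mathbb E\,H^2(p_{\hat x},p_{x^\dagger})\lesssim2^{-2J\alpha}+2^{Jd}/n$. Choose $2^J\asymp n^{1/(2\alpha+d)}$. ∎

## 6. Discussion and Outlook

The two convexity properties of the minimal value function are enough to identify the posterior error. No isoperimetric inequality for the prior is needed, and this is why the results hold for all log-concave priors. Several questions remain.

Theorem 3 uses the Hilbert structure of $\mathbb Y$, whereas the Gaussian result of [23] holds in any Banach norm. We have not proved a version for general norms. The problem resembles the generalized dual Sudakov inequality studied in [18].

The converse in Theorem 2 is proved for white noise and polynomial rates. For other rates Theorem 1 still determines the error, but through $m_{x^\dagger}$ and not through (1.1). For independent observations we give upper bounds only.

The bound of Theorem 4 has the minimax order in Example 1, but we do not claim this for every prior and loss. For $p<2$ that example is stated in $L^p$, and the $L^2$ rate would need a finer argument.

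Finally, mixtures of log-concave priors are usually not log-concave. Hierarchical priors, and hence adaptation to unknown smoothness, are not covered.

## Appendix A. Facts on log-concave measures

We use two results of Borell [5]. A Borel probability measure on $\mathbb X$ with log-concave finite-dimensional marginals is log-concave; this applies to (2.5). Every continuous seminorm has finite moments of all orders under a log-concave measure.

**Lemma A.1 (Prékopa–Leindler inequality).** *Let $s\in(0,1)$, and let $u,v,w\ge0$ be Borel functions on $\mathbb X$ with*
$$w(sx+(1-s)x')\ge u(x)^sv(x')^{1-s}\qquad\text{for all }x,x'.$$
*Then $\int w\,d\Pi\ge(\int u\,d\Pi)^s(\int v\,d\Pi)^{1-s}$. The same holds for the image of $\Pi$ under a continuous affine map.*

*Proof.* Put $U(t)=e^t\,\Pi(u>e^t)$, and define $V$ and $T$ in the same way from $v$ and $w$. Assumption 2.1 and inner regularity give
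$$T(st+(1-s)t')\ge U(t)^sV(t')^{1-s}.$$
Since $\int_{\mathbb R}U\,dt=\int u\,d\Pi$, and likewise for $V$ and $T$, the claim follows from the Prékopa–Leindler inequality on $\mathbb R$ [21, 22]. For image measures, compose with the map. ∎

Functions defined only on a Borel subspace of full measure are extended by zero.

## Appendix B. White noise

Let $(e_i)$ be an orthonormal basis of $\mathbb Y$, and let $(\xi_i)$ be independent standard normal variables. Put $W(h)=\sum_i\xi_i\langle h,e_i\rangle$ wherever the series converges.

This function is jointly measurable. For fixed $(\xi_i)$ it is linear on a Borel subspace. For fixed $h$ the series converges almost surely, with law $N(0,\|h\|^2)$. By Fubini's theorem, the subspace almost surely has full measure under any given Borel probability measure on $\mathbb Y$.

If such a measure $\nu$ has a finite first moment, the partial sums converge in $L^1(\mathbb P\otimes\nu)$. Hence $\int W\,d\nu=W(\int h\,d\nu)$ almost surely.
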